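# The Feigin–Odesskii elliptic algebras are noetherian regular domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every elliptic algebra $Q_{n,k}(E,\tau)$ is a noetherian, Koszul, Artin–Schelter regular domain with the Hilbert series of a polynomial ring. When $\tau$ has finite order, we prove that it is finite over its center and compute its PI degree.

## 1. Results

Fix coprime integers $n>k\ge1$, an elliptic curve $E=\mathbb C/(\mathbb Z+\mathbb Z\eta)$ with $\operatorname{Im}\eta>0$, and $\tau\in E$. The algebra $Q_{n,k}(E,\tau)$ of [OF1] has generators $v_\alpha$, $\alpha\in\mathbb Z/n$, and relations
$$\sum_{r\in\mathbb Z/n}\frac{\theta_{j-i+(k-1)r}(0)}{\theta_{j-i-r}(-\tau)\,\theta_{kr}(\tau)}\,v_{j-r}v_{i+r}=0 .$$
Here the $\theta_\alpha$ are the theta functions of order $n$ of [CKS1]. When $n\tau=0$, the relation space is defined as a limit. The Sklyanin algebras are the case $k=1$.

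**Theorem A.** *For all $n,k,E,\tau$, the algebra $A=Q_{n,k}(E,\tau)$ is*

1. *Koszul, of global dimension $n$, with Hilbert series $(1-\xi)^{-n}$;*
2. *left and right noetherian;*
3. *Artin–Schelter regular, Auslander regular, Cohen–Macaulay and Calabi–Yau;*
4. *a domain and a maximal order.*

**Theorem B.** *Suppose $\tau$ has finite order. Put $s=\operatorname{ord}(n\tau)$ and $c=\gcd(n,k+1)$. Then:*

1. *$A$ has a regular sequence of $n$ normal elements of degree $s$.*
2. *$A$ is free of finite rank over a central polynomial ring in $n$ variables.*
3. *The PI degree of $A$ is*
$$\delta=\operatorname{ord}(c\tau)\cdot s^{(n-c)/2-1}.$$

*Hence every simple $A$-module has dimension at most $\delta$, with equality over a dense open subset of the maximal spectrum of the center.*

### Previous results

Smith [Sm1] proved that $Q_{4,1}$ at torsion points is a maximal order, finite over its center, and found its PI degree; see also [WWY]. His parameter is $-2\tau$ [Sm2], and Theorem B gives his value $\operatorname{ord}(2\tau)$.

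For $k=1$, Tate and Van den Bergh [TV] proved the Hilbert series, regularity, noetherian and domain statements, and finiteness over the center at torsion points. This extended [ATV1, ATV2, SS]. The PI degree was known for $n=3$ [Wa], for $n=4$, and in some cases with $\tau$ of order two [DL].

For general $k$, the best results are those of Chirvasitu, Kanda and Smith [CKS2]. They prove A(1) for non-torsion $\tau$, and Artin–Schelter regularity outside a countable set of $\tau$. Odesskii [Od, §3] conjectures the Hilbert series statement for all $\tau$. He also asserts finiteness over the center at torsion points, referring to [OF2], but I know of no complete proof for general $k$.

### What is new

Theorem A proves the Hilbert series conjecture and removes all exceptional parameters from the results of [CKS2]. It also gives the noetherian and domain properties for general $k$. To my knowledge, the formula for $\delta$ is new even for Sklyanin algebras with $n\ge5$. We do not determine the full center or the non-generic simple modules.

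There are two main steps. Section 3 shows, in any characteristic prime to $n$, that the kernel of an elliptic symmetrizer is generated by a normalizing sequence. Section 4 identifies that kernel over $\mathbb C$ by comparing $A$ with a skew polynomial ring.

Section 3 builds on the fusion procedure of Sklyanin and Cherednik. Section 4 uses a matrix form of the infinite-product twist of [Fr, JKOS], and the difference-equation method of [ABRR]. Degenerations to skew polynomial rings appear in [MPS]. Deducing the noetherian property by reduction to finite fields follows [ATV1, TV].

### Elementary cases

If $n=2$, then $A$ is a polynomial ring. If $n\tau=0$, then $A$ is the Zhang twist of a polynomial ring by $\sigma^{k+1}$, where $\sigma\in GL_n$ has finite order and has order $\operatorname{ord}(\tau)$ in $PGL_n$ [CKS1, §§4–5]. This is a skew polynomial ring at roots of unity, of PI degree $\operatorname{ord}((k+1)\tau)=\operatorname{ord}(c\tau)$. The theorems are standard in these cases, apart from the Calabi–Yau property, which §5.4 treats for all $\tau$.

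From now on, $n\ge3$ and $n\tau\ne0$.

## 2. The R-matrix over a local ring

Let $O$ be a local ring in which $n$ is invertible. A *datum* over $O$ consists of:

- an elliptic curve $E/O$ with a basis $a_1,a_2$ of $E[n]$;
- a root $\omega\in O$ of the $n$-th cyclotomic polynomial;
- a point $\tau\in E(O)$ with $n\tau\neq0$ on the closed fiber.

Let $V$ be free with basis $v_\alpha$, $\alpha\in\mathbb Z/n$. Put $Gv_\alpha=\omega^\alpha v_\alpha$ and $Tv_\alpha=v_{\alpha+1}$. For $a=ia_1+ja_2$ put $U_a=T^jG^i$. Let $P$ be the flip of $V\otimes V$.

We write $\doteq$ for equality up to a unit of $O$ that is independent of the vectors in the formula. The value of a section of a line bundle at an $O$-point is defined up to such a unit.

For $b\in E(O)$, let $\mathcal L_b$ be the pullback of $\mathcal O_E(b)$ under multiplication by $n$, with its natural $E[n]$-linearization. Write $[z-y]$ for the canonical invariant section of $\mathcal L_{ny}$. Its divisor is $y+E[n]$. We use three standard facts.

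**(F1)** Replacing $z$ by $z-y$ turns $\mathcal L_b$ into $\mathcal L_{b+ny}$. Also $\mathcal L_b\otimes\mathcal L_{b'}\cong\mathcal L_{b''}\otimes\mathcal L_{b+b'-b''}$ equivariantly.

**(F2)** $H^0(\mathcal L_b)$ has a basis of $E[n]$-eigenvectors $\vartheta_{b,a}$, $a\in E[n]$, with divisors $\{nz=b+a\}$. Each character occurs once. Indeed, the eigensheaves of $[n]_*\mathcal O_E$ are the bundles $\mathcal O_E((a)-(0))$.

**(F3)** Let $\mathcal M$ have positive degree and let $M$ be any $O$-module. Multiplication by $[z-y]$ identifies $M\otimes H^0(\mathcal M)$ with the elements of $M\otimes H^0(\mathcal M\otimes\mathcal L_{ny})$ vanishing on $y+E[n]$. Indeed, restriction to this divisor gives a short exact sequence of free $O$-modules.

An *operator of type $b$ on $M$* is an element $L\in\operatorname{Hom}(V\otimes M,M\otimes V)\otimes H^0(\mathcal L_b)$ satisfying
$$L(z+a)=(1\otimes U_a^{-1})L(z)(U_a\otimes1)\qquad(a\in E[n]).\tag{2.1}$$
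The $U_a$ form a basis of $\operatorname{End}V$ in which each character of the conjugation action occurs once. By (F2), the operators of type $b$ are therefore exactly
$$L(z)(u\otimes m)=\sum_{a\in E[n]}\vartheta_{b,a}(z)\,g_a(m)\otimes h_a(u).\tag{2.2}$$
Here the $h_a$ are a fixed reordering of the $U_a$, and the $g_a\in\operatorname{End}M$ are arbitrary.

All $\vartheta_{\tau,a}(0)$ are units. So, after trivializing $\mathcal L_\tau$ at $0$, there is a unique operator $R$ of type $\tau$ on $V$ with $R(0)=1$. By uniqueness it commutes with every $U_a\otimes U_a$. The algebra of the datum is
$$A=O\langle V\rangle/(\operatorname{im}R(\tau)).$$

**The complex case.** Put $\mathbf e(z)=e^{2\pi iz}$, and take $a_1=1/n$, $a_2=\eta/n$, $\omega=\mathbf e(k/n)$. Lift $\tau$ to $\mathbb C$ and set
$$x=\mathbf e(z),\qquad p=\mathbf e(\eta/n),\qquad t=\mathbf e(\tau),\qquad q=t^n.$$
In the usual theta trivialization, $R$ is the unique entire function with $R(0)=1$ and
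$$\begin{aligned}R(z+\tfrac1n)&=(1\otimes G^{-1})R(z)(G\otimes1),\\ R(z+\tfrac\eta n)&=-tx^{-n}(1\otimes T^{-1})R(z)(T\otimes1).\end{aligned}\tag{2.3}$$
By [CKS2, §2], the matrix $R_\tau(z)$ of that paper, multiplied by $\mathbf e(n(n+1)z/2)$, has these properties. It follows from [CKS2] that $A=Q_{n,k}(E,\tau)$ and
$$R_1(u)R_2(u+v)R_1(v)=R_2(v)R_1(u+v)R_2(u),\qquad R(-\tau)R(\tau)=0,\tag{2.4}$$
where $R_i$ acts in tensor positions $i,i+1$.

Every complex datum takes this form in every uniformization. Indeed, $U_{1/n}$ and $U_{\eta/n}$ commute up to a primitive $n$-th root of unity, so up to scalars they are simultaneously conjugate to a pair $G,T$. An $SL_2(\mathbb Z)$ change of lattice basis preserves this root of unity, and hence $k$. In particular, **a torsion point $\tau$ may be taken to lie in $\mathbb Q$**.

**Universal data.** Data are classified by an open subscheme of the universal elliptic curve with full level $n$ structure over $\mathbb Z[1/n,\omega]$. This scheme is smooth over $\mathbb Z[1/n]$ [KM]. So every datum is a base change of one over a local subring of $\mathbb C$ with $\tau$ non-torsion. We call the data over the local rings of this scheme *universal*. It follows that (2.4) holds for all data.

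**The mirror datum.** Replacing $(a_1,a_2)$ by $(-a_1,-a_2)$ replaces $R$ by $PRP$. This follows from uniqueness and commutation with $U_a\otimes U_a$. It replaces $A$ by $A^{\rm op}$.

## 3. Normal elements

Attach parameters in $E$ to the factors of a tensor power of $V$. Exchange adjacent factors with parameters $y,y'$, in that order, using $R(y-y')$. By (2.4), the product along a reduced word depends only on the permutation. In particular,
$$\mathbf R_d(z)=R_d(z-(d-1)\tau)\cdots R_2(z-\tau)R_1(z)$$
moves a factor with parameter $z$ past factors with parameters $0,\tau,\dots,(d-1)\tau$. Since
$$R_2(z-\tau)R_1(z)R_2(\tau)=R_1(\tau)R_2(z)R_1(z-\tau),$$
it descends to a map $V\otimes A_d\to A_d\otimes V$. It satisfies (2.1).

Below, $A$ acts on $A\otimes V$ by left multiplication on the first factor. We do not assume that $A$ is flat over $O$.

**Lemma 3.1.** *Put $L_0(z)(u\otimes1)=[z]\,1\otimes u$. For $d\ge1$ there is an operator $L_d$ of type $d\tau$ on $A_d$ such that*
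$$\mathbf R_d(z)\doteq[z-\tau]\cdots[z-(d-1)\tau]\,L_d(z),\tag{3.1}$$
$$L_d(0)(u\otimes va)\doteq u\cdot L_{d-1}(-\tau)(v\otimes a)\qquad(u,v\in V,\ a\in A_{d-1}).\tag{3.2}$$

*Proof.* Take $L_1=R$. For $d\ge2$, write $R(z)(u\otimes v)=\sum v'\otimes u'$ and define
$$N(z)(u\otimes v\otimes a)=\sum v'\cdot L_{d-1}(z-\tau)(u'\otimes a).$$
By induction, $\mathbf R_d(z)\doteq[z-2\tau]\cdots[z-(d-1)\tau]N(z)$. By (F3), $N$ factors through $V\otimes A_d$ and satisfies (2.1).

By (3.2) for $d-1$, we have $L_{d-1}(0)(u'\otimes a)=u'\cdot y$ with $y$ independent of $u'$. Hence $N(\tau)(u\otimes v\otimes a)=\sum v'u'\cdot y$. This is zero, because the image of $R(\tau)$ consists of relations.

By (2.1), $N$ vanishes on $\tau+E[n]$. So $L_d=N/[z-\tau]$ exists by (F3), and has type $d\tau$ by (F1). Evaluating at $0$ gives (3.2), since $R(0)=1$ and $[-\tau]$ is a unit. ∎

Let $\Pi_d\in\operatorname{End}(V^{\otimes d})$ be the operator that reverses factors with parameters $0,\tau,\dots,(d-1)\tau$. Put
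$$\kappa_d=\prod_{1\le i<j\le d}[(j-i)\tau]\in O.$$

**Lemma 3.2.** *There are operators $F_d\in\operatorname{End}(V^{\otimes d})$, with $F_0=1$, that factor through $A_d$, commute with base change up to units, and satisfy*
$$\Pi_d\doteq\kappa_dF_d,\qquad F_{d+1}(va)\doteq(F_d\otimes1)L_d(-\tau)(v\otimes a).\tag{3.3}$$
*Over an algebraically closed field, put $I_d=\ker(F_d\colon A_d\to V^{\otimes d})$. Then $I=\bigoplus I_d$ is a two-sided ideal, and it is the same for the mirror datum. Both $\mathbf R_d(z)$ and $L_d(z)$ map $V\otimes I_d$ into $I_d\otimes V$.*

*Proof.* First take a universal datum, so that $O$ is a domain and $\kappa_d\ne0$. For every $i$, $\Pi_d$ has an expression with rightmost factor $R_i(-\tau)$. By (2.4), it kills the relations of $A$.

If $F_d=\Pi_d/\kappa_d$ has entries in $O$, it therefore factors through $A_d$. Now $\Pi_{d+1}=(\Pi_d\otimes1)\mathbf R_d(-\tau)$. By (3.1), $F_{d+1}$ has entries in $O$ and satisfies (3.3). This constructs all $F_d$ by induction.

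Comparing two reduced words for the reversal of $d+1$ factors gives
$$(F_d\otimes1)\mathbf R_d(z)\doteq\mathbf R'_d(z)(1\otimes F_d),$$
where $\mathbf R'_d$ uses the $d$ parameters in reverse order. Also, the mirror $F_d$ is the conjugate of $F_d$ by the reversal of tensor factors, since this is true of $\Pi_d$. All these identities pass to arbitrary data by base change.

Now work over an algebraically closed field. The last display gives the assertion about $\mathbf R_d(z)$. The assertion about $L_d(z)$ follows for general $z$, hence for all $z$. Then (3.3) gives $VI_d\subseteq I_{d+1}$. The mirror datum gives $I_dV\subseteq I_{d+1}$. ∎

Combining (3.2) and (3.3), over a field we obtain:
$$\text{if }a\in I_d,\text{ there is }y\in I_{d-1}\otimes V\text{ with }L_d(0)(u\otimes a)=u\cdot y\text{ for all }u.\tag{3.4}$$

**Proposition 3.3.** *Take a datum over an algebraically closed field, and let $d\ge1$. Let $\mathfrak a$ be the ideal generated by $I_{<d}$, and put $W=I_d/\mathfrak a_d$. There are $\phi\in\{U_a\}$ and $\gamma\in GL(W)$ such that, in $A/\mathfrak a$,*
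$$w\,\phi(u)=u\,\gamma(w)\qquad(w\in W,\ u\in V).\tag{3.5}$$

*Proof.* Assume $W\ne0$. The operator $\mathbf R_d$ is a product of shifted operators $\mathbf R_j$ acting on consecutive blocks. By Lemma 3.2, it therefore maps $V\otimes\mathfrak a_d$ into $\mathfrak a_d\otimes V$. Thus $L_d$ induces an operator of type $d\tau$ on $W$. This operator is bijective for general $z$, because $R(z)$ is. It vanishes at $z=0$ by (3.4).

In its expansion (2.2), only terms with $\vartheta_{d\tau,a}(0)=0$ can occur. This condition means $a=-d\tau$. Hence $b=-d\tau$ lies in $E[n]$, and on $W$ there is a single term:
$$L_d(z)(u\otimes w)=\vartheta(z)\,g(w)\otimes h(u).$$
Here $g\in GL(W)$, $h\in\{U_a\}$, and $\vartheta$ has divisor $E[n]$.

Apply $\mathbf R_{d+1}(z)=R_{d+1}(z-d\tau)(\mathbf R_d(z)\otimes1)$ and (3.1). For $w\in I_d$ and $u,v\in V$ we get, modulo $\mathfrak a\otimes V$,
$$[z-d\tau]\,L_{d+1}(z)(u\otimes wv)\doteq\vartheta(z)\,g(w)\cdot R(z-d\tau)(hu\otimes v).$$
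Both scalar factors have a simple zero at $0$, and $R(b)\doteq U_b\otimes U_b^{-1}$. Therefore
$$L_{d+1}(0)(u\otimes wv)\doteq g(w)\,(U_bhu)\otimes U_b^{-1}v.$$

Since $wv\in I_{d+1}$, (3.4) says that the left side is $u\cdot y$, with $y\in I_d\otimes V$ independent of $u$. Fix $v\ne0$, and apply to the last factor a linear form that is nonzero on $U_b^{-1}v$. Let $\phi\in\{U_a\}$ be proportional to $U_bh$. As $g$ is onto, we conclude that for every $w\in W$ there is $w'\in W$ with $w\phi(u)=uw'$ for all $u$.

Put $W_l=\{w:Vw=0\}$ and $W_r=\{w:wV=0\}$, with products taken in $A/\mathfrak a$. The rule $w\mapsto w'$ defines a linear map $W\to W/W_l$ with kernel $W_r$. So $\dim W_l\le\dim W_r$. The mirror datum gives the opposite inequality. The map is therefore onto and lifts to an automorphism $\gamma$ of $W$. ∎

**Corollary 3.4.** *If $F_d=0$ for some $d$, then $A$ has a finite normalizing sequence of homogeneous elements of positive degree with finite-dimensional quotient.*

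*Proof.* By (3.5), a basis of $W$ that triangularizes $\gamma$ is a normalizing sequence in $A/\mathfrak a$. Concatenate these sequences in degrees $1,\dots,d$. The resulting ideal contains $I_d=A_d$. ∎

## 4. Comparison with a skew polynomial ring

We work over $\mathbb C$, with $x,p,t,q$ as in §2. Let $\langle m\rangle\in\{1,\dots,n\}$ be the residue of $m$ modulo $n$. Put $\nu=\mathbf e(-(n+1)\tau/2)$.

### 4.1. The trigonometric matrix

Define
$$r(x)(v_\alpha\otimes v_\beta)=\nu\Big((1-x^n)\,t^{\langle\beta-\alpha\rangle}v_\alpha\otimes v_\beta+(q-1)\,x^{\langle k(\alpha-\beta)\rangle}v_\beta\otimes v_\alpha\Big).$$
The standard multiparameter Hecke symmetry
$$B(v_\alpha\otimes v_\beta)=t^{\langle\beta-\alpha\rangle}v_\beta\otimes v_\alpha+(q-1)\,\mathbf 1_{\langle k\alpha\rangle>\langle k\beta\rangle}\,v_\alpha\otimes v_\beta$$
satisfies the braid relation and $(B-q)(B+1)=0$. With $\Delta(y)v_\alpha=y^{\langle k\alpha\rangle}v_\alpha$ and $x=x_1/x_2$, we have
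$$Pr(x)=\nu\,\big(\Delta(x_2)\otimes\Delta(x_1)\big)^{-1}\big((1-x^n)B+(q-1)x^n\big)\big(\Delta(x_1)\otimes\Delta(x_2)\big).\tag{4.1}$$
The middle factor is the usual Baxterization of $B$.

Take labelled copies $V_i$ of $V$ with variables $x_i$, and let $r_{ij}$ be $r(x_i/x_j)$ acting on $V_i\otimes V_j$. By (4.1),
$$r_{12}r_{13}r_{23}=r_{23}r_{13}r_{12},\qquad r_{12}r_{21}=\rho(x),$$
where
$$\rho(x)=\rho(x^{-1})=-t^{-1}x^{-n}(1-q^{-1}x^n)(1-qx^n).$$
Also $r(1)=\nu(q-1)P$. The matrix $r$ commutes with $T\otimes T$, and with $g\otimes g$ for every diagonal $g$.

The image of $Pr(t)$ is the relation space of the skew polynomial ring
$$A^0:\qquad v_\alpha v_\beta=t^{\langle\beta-\alpha\rangle-\langle k(\alpha-\beta)\rangle}\,v_\beta v_\alpha.\tag{4.2}$$

### 4.2. The twist

On matrix-valued meromorphic functions, let $\sigma_i$ be conjugation by $T$ on $V_i$ combined with the substitution $x_i\mapsto px_i$:
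$$\sigma_i f=T_i\,f(\dots,px_i,\dots)\,T_i^{-1}.$$

Put $D=r(0)$. Since $\prod_{m=1}^n\nu t^m=1$, there is a unique $f\colon\mathbb Z/n\to\mathbb C^\times$ with $f(0)=1$ and $f(m-1)=\nu t^{\langle m\rangle}f(m)$. It is even, because $\langle1-m\rangle=n+1-\langle m\rangle$. Let $H$ multiply $v_\alpha\otimes v_\beta$ by $f(\beta-\alpha)$. Then
$$\sigma_2H=\sigma_1^{-1}H=HD.$$

Let $X,Y,Z$ denote disjoint words in distinct labels. Put $\sigma_X=\prod_{i\in X}\sigma_i$. Extend $r_{ij}$ to words by
$$r_{X,YZ}=r_{X,Y}r_{X,Z},\qquad r_{XY,Z}=r_{Y,Z}r_{X,Z},$$
and extend $D$ and $H$ in the same way. Induction on lengths gives
$$r_{X,Y}r_{X,Z}r_{Y,Z}=r_{Y,Z}r_{X,Z}r_{X,Y}.\tag{4.3}$$
Since $r$ commutes with diagonal $g\otimes g$, the operator $H_{XY,Z}$ commutes with $r_{X,Y}$, and $H_{X,YZ}$ commutes with $r_{Y,Z}$.

Define
$$\Phi_{X,Y}=\lim_{m\to\infty}\sigma_X^m(H_{X,Y})\,\sigma_X^m(r_{X,Y})\cdots\sigma_X(r_{X,Y}).$$
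Omitting subscripts, consecutive partial products differ by the left factor $\sigma^m(HrD^{-1}H^{-1})=1+O(|p|^m)$. Consequently:

- $\Phi_{X,Y}$ is holomorphic in $\tau$, in $|p|<1$, and in the ratios $x_i/x_j\in\mathbb C$ for $i\in X$, $j\in Y$.
- It equals $H_{X,Y}$ when these ratios vanish, and when $p=0$.
- It is invertible wherever all its factors are.

Shifting the product gives
$$\sigma_X^{-1}\Phi_{X,Y}=\sigma_Y\Phi_{X,Y}=\Phi_{X,Y}\,r_{X,Y}.\tag{4.4}$$

**Lemma 4.1.** $\ \Phi_{X,Y}\Phi_{XY,Z}=\Phi_{Y,Z}\Phi_{X,YZ}$.

*Proof.* Call the two sides $J$ and $J'$. Consider the operations
$$\mathsf a(K)=\sigma_X^{-1}(K)\,r_{X,YZ}^{-1},\qquad \mathsf b(K)=\sigma_Z(K)\,r_{XY,Z}^{-1}.$$
They commute, since (4.3) and $\sigma_X^{-1}r_{X,Z}=\sigma_Zr_{X,Z}$ give
$$r_{X,YZ}\,\sigma_X^{-1}(r_{XY,Z})=r_{XY,Z}\,\sigma_Z(r_{X,YZ}).$$

By (4.4), $\mathsf bJ=J$. So $\mathsf b$ also fixes $\mathsf aJ$, and $(\mathsf aJ)J^{-1}$ is $\sigma_Z$-invariant. Scale all $Z$-variables to infinity. Then $J\to\Phi_{X,Y}H_{XY,Z}$, and
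$$\mathsf aJ\ \to\ \Phi_{X,Y}\,r_{X,Y}\,H_{XY,Z}\,D_{X,Z}\,(r_{X,Y}D_{X,Z})^{-1}=\Phi_{X,Y}H_{XY,Z}.$$
Thus $(\mathsf aJ)J^{-1}$ tends to $1$. It is invariant under $\sigma_Z^{-n}$, which only multiplies the $Z$-variables by $p^{-n}$. Hence $\mathsf aJ=J$.

Likewise $\mathsf aJ'=J'$. Both $J'$ and $\mathsf bJ'$ tend to $\Phi_{Y,Z}H_{X,YZ}$ as the $X$-variables tend to zero, so $\mathsf bJ'=J'$.

Therefore $J'J^{-1}$ is invariant under both $\sigma_X$ and $\sigma_Z$. When both limits are taken, $J$ and $J'$ tend to $H_{X,Y}H_{X,Z}H_{Y,Z}$. So $J'=J$. ∎

Define $J_X$ by $J_X=1$ for words of length at most one, and $J_{XY}=J_XJ_Y\Phi_{X,Y}$. By Lemma 4.1, this is independent of the bracketing. In particular,
$$J_{XijY}=J_XJ_Y\,\Phi_{i,j}\,\Phi_{X,ij}\,\Phi_{Xij,Y}.$$
Applying (4.3) to each factor of the infinite products gives
$$\Phi_{Xij,Y}\,r_{ij}=r_{ij}\,\Phi_{Xji,Y},\qquad \Phi_{X,ij}\,r_{ij}=r_{ij}\,\Phi_{X,ji}.$$
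It follows that
$$J_{XijY}\,r_{ij}=\mathcal R_{ij}\,J_{XjiY},\qquad\text{where }\ \mathcal R_{ij}=\Phi_{i,j}\,r_{ij}\,\Phi_{j,i}^{-1}.\tag{4.5}$$

Write $\mathcal R(x)=\mathcal R_{12}$, and put
$$\pi(x)=\prod_{m\ge1}(1-q^{-1}p^{nm}x^n)(1-qp^{nm}x^n).$$

**Lemma 4.2.** *If $\pi(1)\ne0$, then*
$$P\mathcal R(x)=\nu(q-1)\,\frac{\pi(1)}{\pi(x^{-1})}\,R(z).$$

*Proof.* The matrix $(1-q^{-1}x^n)(1-qx^n)\,r_{12}^{-1}=-tx^nr_{21}$ is polynomial in $x$. So $\pi(x)\Phi_{1,2}^{-1}$ is entire, and $\widetilde{\mathcal R}=\pi(x^{-1})\mathcal R$ is holomorphic on $\mathbb C^\times$.

By (4.4), $\mathcal R=\sigma_1^{-1}(\Phi_{1,2})\,\Phi_{2,1}^{-1}$, and so
$$\sigma_1\mathcal R=\Phi_{1,2}\,r_{21}^{-1}\,\Phi_{2,1}^{-1}=\rho^{-1}\mathcal R.$$
Therefore
$$\sigma_1\widetilde{\mathcal R}=\frac{(1-q^{-1}x^{-n})(1-qx^{-n})}{\rho(x^{-1})}\,\widetilde{\mathcal R}=-tx^{-n}\,\widetilde{\mathcal R}.$$

Now combine conjugation by $G$ on $V_1$ with $x_1\mapsto\mathbf e(1/n)x_1$. This operation commutes with the $\sigma_i$ and fixes $r_{12}$, $r_{21}$ and $H$. So it fixes $\widetilde{\mathcal R}$. Thus $P\widetilde{\mathcal R}$ satisfies (2.3).

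At $x=1$ we have $\Phi_{2,1}=P\Phi_{1,2}P$, so $P\widetilde{\mathcal R}(1)=\nu(q-1)\pi(1)$. The uniqueness of $R$ finishes the proof. ∎

### 4.3. Consequences

**Proposition 4.3.** *Theorem A(1) holds. If $\tau$ is torsion and $s=\operatorname{ord}(n\tau)$, then*
$$I=I_sA,\qquad\dim I_s=n,\qquad H_{A/I}(\xi)=\Big(\frac{1-\xi^s}{1-\xi}\Big)^n.$$
*In particular, $F_d=0$ for $d>n(s-1)$.*

*Proof.* By §2 we may assume that $\tau$ is non-torsion or lies in $\mathbb Q$. In both cases $p^{nm}q^j\ne1$ for all $m\ge1$ and $j\in\mathbb Z$. So every $\Phi_{X,Y}$ is invertible when all $x_i$ are powers of $t$. The scalar in Lemma 4.2 is finite and nonzero at such points.

Identify a product of $d$ labelled copies of $V$ with $V^{\otimes d}$ by reading a word from right to left. Then $J_X$ becomes a matrix $J_d(y_1,\dots,y_d)$, and (4.5) reads
$$J_d(\dots,y_{i+1},y_i,\dots)\,(Pr)_i(y_i/y_{i+1})=(P\mathcal R)_i(y_i/y_{i+1})\,J_d(\dots,y_i,y_{i+1},\dots).\tag{4.6}$$

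Put $\mathbf J_d=J_d(1,t,\dots,t^{d-1})$. By (4.6), this invertible matrix carries $\operatorname{im}(Pr)_i(t)$ onto $\operatorname{im}R_i(\tau)$, for all $i$ simultaneously. These subspace configurations determine the Hilbert series of a quadratic algebra and of its quadratic dual. They also determine Koszulness, by Backelin's distributivity criterion [PP, Ch. 2, Thm. 4.1]. Since $A^0$ satisfies A(1), so does $A$.

Now let $\tau\in\mathbb Q$, so that $q$ has order $s$. Let $\Sigma_d=\sum_{w\in S_d}B_w$ be the Hecke symmetrizer, and put
$$F_d^0=\Sigma_d\,\big(\Delta(1)\otimes\Delta(t)\otimes\dots\otimes\Delta(t^{d-1})\big).$$

Temporarily let $\tau$ vary, and work over the local ring of holomorphic germs at the given value. There $[m\tau]\doteq1-q^m$. By (4.1), the trigonometric analogue of $\Pi_d/\kappa_d$ is, up to a unit and the outer $\Delta$ factors, a product of terms
$$B_l+\frac{q-1}{q^{j-i}-1}$$
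along a reduced word for the longest permutation $w_0$. For every $l$, this product can be arranged to end in $B_l+1$. It is therefore a multiple of $\Sigma_d$ in the Hecke algebra. Its coefficient of $B_{w_0}$ is $1$, so it equals $\Sigma_d$.

Repeated use of (4.6) now gives, for all $d$ and $m$,
$$(F_d\otimes1^{\otimes m})\,\mathbf J_{d+m}=C\,(F_d^0\otimes1^{\otimes m}),\tag{4.7}$$
with $C$ invertible over the ring of germs. Specialize back to the given $\tau$.

By (4.7), $F_d^0$ factors through $A^0_d$. It preserves multidegrees, and each multidegree component of $A^0$ is one-dimensional. The component of $V^{\otimes d}$ of multidegree $\mu$ is the Hecke permutation module of type $\mu$. On it, $\Sigma_d$ vanishes exactly when $\prod_\alpha[\mu_\alpha]_q!=0$, that is, when some $\mu_\alpha\ge s$. So the kernels of the $F_d^0$ form the ideal $I^0=\sum_\alpha v_\alpha^sA^0$.

By (4.7), the isomorphism $A_d^0\to A_d$ induced by $\mathbf J_d$ carries $I_d^0$ onto $I_d$. It also carries $I_s^0A^0_{d-s}$ onto $I_sA_{d-s}$. The assertions follow. ∎

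## 5. Proof of Theorem A

### 5.1. Reduction to positive characteristic

Our complex datum is defined over a finitely generated subring $O_0\subset\mathbb C$ in which $n$ is invertible and over which $n\tau$ is disjoint from the zero section. Choose a homomorphism $O_0\to K=\overline{\mathbb F}_\ell$ for some prime $\ell$. By the extension theorem for places, it extends to a valuation ring $O$ of $\mathbb C$ with residue field $K$.

The reduction $\bar\tau\in E(K)$ has some finite order $N$. The scheme $E[N]$ is finite and flat over $O$, and $O$ is integrally closed with algebraically closed fraction field. Hence $\bar\tau$ lifts to a torsion point $\tau_0\in E[N](O)$.

By Proposition 4.3, the matrix $F_d$ for $\tau_0$ vanishes over $\mathbb C$ for large $d$. It therefore vanishes over $O$, and then over $K$. Thus Corollary 3.4 applies to the algebra $A_K$ of the reduced datum, which is the same for $\tau$ and $\tau_0$.

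Let $\mathcal A\subset A$ be the $O$-subalgebra generated by the $v_\alpha$. Each $\mathcal A_d$ is finitely generated and torsion-free, hence free. The algebra $\bar A=\mathcal A\otimes_OK$ is a quotient of $A_K$. So it too has a normalizing sequence with finite-dimensional quotient.

A connected graded algebra is noetherian if its quotient by a homogeneous normal element of positive degree is noetherian [ATV1, Lemma 8.2]. So $\bar A$ is noetherian.

It also has *enough normal elements*: every graded prime quotient other than $K$ has a nonzero homogeneous normal element of positive degree. Take the first member of the sequence that survives in that quotient.

### 5.2. The noetherian property

Let $\mathfrak b$ be a graded left ideal of $A$. In each degree, $\mathfrak b\cap\mathcal A$ is a direct summand of $\mathcal A$, since the quotient is finitely generated and torsion-free. Its reduction is therefore a left ideal of $\bar A$ with the same Hilbert function as $\mathfrak b$.

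Strictly ascending chains thus reduce to strictly ascending chains. So $A$ is graded left noetherian, and hence left noetherian. The same argument applies on the right. This proves A(2).

### 5.3. Regularity

A noetherian connected graded algebra with enough normal elements satisfies the condition $\chi$ [AZ, Cor. 8.12]. It has a graded Auslander balanced dualizing complex, whose canonical dimension is GK dimension [YZ, Thms. 5.13, 5.14]. By local duality, every finitely generated graded $\bar A$-module $M$, on either side, therefore satisfies:

- **(a)** $\operatorname{Ext}^j(K,M)$ is finite-dimensional for all $j$;
- **(b)** $H^j_{\mathfrak m}(M)=0$ for $j>\operatorname{GKdim}M$;
- **(c)** the graded dual of $H^j_{\mathfrak m}(M)$ is finitely generated, of GK dimension at most $j$.

Let $M$ be a finitely generated graded $A$-module. Homogeneous generators span an $\mathcal A$-submodule $\mathcal M$ that is finite free over $O$ in each degree. Its reduction $\bar M$ has the same Hilbert function as $M$.

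By Nakayama's lemma, a resolution of $\bar M$ by finitely generated graded free modules lifts to a resolution of $\mathcal M$. Indeed, at each step the kernel is a direct summand in each degree, so it commutes with reduction. For two modules $M',M$, semicontinuity of ranks gives
$$\dim\operatorname{Ext}^j_A(M',M)_m\le\dim\operatorname{Ext}^j_{\bar A}(\bar M',\bar M)_m.$$

Taking $M'=\mathbb C$ proves (a) for $A$. By (a), the direct system defining $H^j_{\mathfrak m}$ stabilizes in each degree, over both algebras. Taking $M'=A/A_{\ge l}$ with $l$ large gives
$$\dim H^j_{\mathfrak m}(M)_m\le\dim H^j_{\mathfrak m}(\bar M)_m.\tag{5.1}$$

Since $A$ is noetherian of global dimension $n$, there is a spectral sequence
$$\operatorname{Ext}^i_{A^{\rm op}}\big(\operatorname{Ext}^j_A(M,A),A\big)\ \Rightarrow\ M,\tag{5.2}$$
whose abutment lies in total degree $i-j=0$.

Take $M=\mathbb C$, and let $i$ be minimal with $\operatorname{Ext}^i_{A^{\rm op}}(\mathbb C,A)\ne0$. The module $\operatorname{Ext}^n_A(\mathbb C,A)$ is nonzero and finite-dimensional. So the corner term $(i,n)$ is nonzero and survives, which forces $i=n$. By symmetry, only $\operatorname{Ext}^n(\mathbb C,A)$ is nonzero on either side. By (5.2), the product of the two dimensions is $1$. Thus $A$ is Artin–Schelter regular.

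Local duality for $A$ now identifies $\operatorname{Ext}^i_A(M,A)$ with the graded dual of $H^{n-i}_{\mathfrak m}(M)$, up to shift. The GK dimension of a finitely generated graded module is determined by its Hilbert function. So (5.1), (b) and (c) give, on both sides,
$$j(M)\ge n-\operatorname{GKdim}M,\qquad\operatorname{GKdim}\operatorname{Ext}^i_A(M,A)\le n-i,$$
where $j(M)$ is the grade of $M$.

It follows that every graded submodule of $\operatorname{Ext}^i_A(M,A)$ has grade at least $i$. This is the graded Auslander condition. By (5.2), $M$ is filtered by subquotients of the modules $\operatorname{Ext}^i(\operatorname{Ext}^i(M,A),A)$ with $i\ge j(M)$. Hence $\operatorname{GKdim}M\le n-j(M)$, which gives the graded Cohen–Macaulay condition.

The graded conditions imply the ungraded ones [Le, §§3, 5]. A noetherian connected graded algebra that is Auslander regular and Cohen–Macaulay is a domain and a maximal order [Le, Thm. 4.8; St]. This proves A(4).

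### 5.4. The Calabi–Yau property

Here $\tau\in\mathbb C$ is arbitrary. Let $\mathsf w$ span the intersection of the $n-1$ relation subspaces of $V^{\otimes n}$, and let $\operatorname{cyc}$ be cyclic rotation. For a Koszul Artin–Schelter regular algebra, there is $\mu\in GL(V)$ with
$$(\mu\otimes1^{\otimes(n-1)})\operatorname{cyc}(\mathsf w)=(-1)^{n-1}\mathsf w,$$
and the algebra is Calabi–Yau if $\mu=1$ [MS].

The group generated by $G$ and $T$ preserves $\mathbb C\mathsf w$ and acts irreducibly on $V$. So $\mathsf w$ has full rank in each tensor slot, and $\mu$ is unique. Hence $\mu$ commutes with $G$ and $T$, and is a scalar. As $\operatorname{cyc}^n=1$, this scalar is an $n$-th root of unity.

The line $\mathbb C\mathsf w$ varies continuously with $\tau$, so $\mu$ is constant. At $\tau=0$, $A$ is a polynomial ring and $\mu=1$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

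### 6.1. A central polynomial ring

By Proposition 4.3, $I_{<s}=0$. So (3.5) holds in $A$ itself, with $W=I_s$ of dimension $n$.

The matrix $\phi$ extends to an automorphism of $A$ with $\phi^{2n}=1$. Iterating (3.5) gives $w\,\phi(a)=a\,\gamma^d(w)$ for $a\in A_d$. Take $a=w$ and cancel $w$, using that $A$ is a domain. This gives $\gamma^s(w)=\phi(w)$. Therefore $\gamma^e=1$, where $e=2ns$.

Choose an eigenbasis $w_1,\dots,w_n$ for $\gamma$. By (3.5), each $w_i$ is normal and $z_i=w_i^e$ is central.

Let $b$ run through homogeneous lifts of a basis of $A/WA$. By normality, the elements
$$w_1^{m_1}\cdots w_n^{m_n}\,b\qquad(m_i\ge0)$$
span $A$. The Hilbert series in Proposition 4.3 shows that they form a basis. So $w_1,\dots,w_n$ is a regular sequence. The $z_i$ are algebraically independent, and the displayed elements with all $m_i<e$ form a basis of $A$ over $\mathbb C[z_1,\dots,z_n]$. This proves B(1) and B(2).

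### 6.2. The algebras $A$ and $A^0$ have the same PI degree

Fix $\tau\in\mathbb Q$, and let $p$ range over the whole disc $|p|<1$. Let $A(p)$ be the algebra with relation space $\operatorname{im}P\mathcal R(t)$. For $p\neq0$, it is the elliptic algebra with $p=\mathbf e(\eta/n)$. At $p=0$ we have $\Phi_{1,2}=H$. Since $f$ is even, this gives $\mathcal R=r$ and $A(0)=A^0$.

The matrices $\mathbf J_d$ are holomorphic and invertible on the whole disc. So the $A(p)$ form a holomorphic family of graded algebras, and the spaces $W(p)=\mathbf J_s(I_s^0)$ form a subbundle. Every $A(p)$ is a domain.

For fixed $\phi$, the maps $u\mapsto w\phi(u)$ with $w\in W(p)$ form a subbundle of $\operatorname{Hom}(V,A(p)_{s+1})$. So do the maps $u\mapsto uw$. These two subbundles agree on an analytic subset of the disc. By (3.5), these finitely many subsets cover the punctured disc, so one of them is the whole disc.

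Hence (3.5) holds for all $p$, with a single $\phi$ and a holomorphic $\gamma(p)$ satisfying $\gamma(p)^e=1$. On a small disc $\mathbb D$ about any point, we may therefore choose the $w_i$ and $b$ of §6.1 holomorphically. Specializing the $z_i$ gives a holomorphic family of finite-dimensional algebras over $\mathbb D\times\mathbb C^n$.

Let $\delta(p)$ be the PI degree of $A(p)$. The generic fiber of $A(p)$ over $\mathbb C[z_1,\dots,z_n]$ is a finite-dimensional division algebra in characteristic zero. So, for each $p$, the general fiber is a product of copies of $M_{\delta(p)}(\mathbb C)$.

The semisimple locus in $\mathbb D\times\mathbb C^n$ is the complement of the zero set of the discriminant of the trace form. It is therefore connected. Semisimple algebras are rigid, so the isomorphism type of the fiber is constant on this locus. Thus $\delta(p)$ is locally constant, and hence equal to $\delta(0)$.

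### 6.3. The PI degree of $A^0$

Let $N=\operatorname{ord}(\tau)$, which is the order of $t$. Let $\mathsf M$ be the integer matrix of exponents in (4.2). By [DP, Prop. 7.1], $\delta(0)^2$ is the cardinality of the image of $\mathsf M$ in $(\mathbb Z/N)^n$. If $c=n$, then $\mathsf M=0$ and $\delta=1$, as claimed. So assume $c<n$.

Choose $l>0$ with $kl\equiv-1\pmod n$. Then $\gcd(n,l-1)=c$. Identify $\mathbb Z^n$ with $\mathbb Z[y]/(y^n-1)$. Up to sign, $\mathsf M$ is multiplication by
$$g(y)=\sum_{j=1}^nj\,(y^j-y^{lj}).$$
We have $g(1)=0$. For $\zeta^n=1$ with $\zeta\neq1$,
$$g(\zeta)=\frac{n\zeta\,(\zeta^{l-1}-1)}{(\zeta-1)(\zeta^l-1)}.$$
So $g=(y^c-1)g_1$ for an integer polynomial $g_1$.

The ideal $(y^c-1)$ is a direct summand of $\mathbb Z^n$ as an abelian group. It is isomorphic as a module to
$$S=\mathbb Z[y]/(\psi),\qquad\psi=\frac{y^n-1}{y^c-1},$$
and the image of $\mathsf M$ corresponds to $g_1S$.

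In $S$, the non-zero-divisors $y^l-1$ and $y-1$ generate the same ideal. So do $y^{l-1}-1$ and $y^c-1$. Hence $g_1$ is a unit times $n(y-1)^{-2}$.

Put $m=n/c$. The integer $n-c$ is even, since $k$ is odd whenever $n$ is even. Modulo $(y-1)^2$,
$$\psi\equiv m\Big(1+\frac{n-c}{2}(y-1)\Big),$$
and the second factor is a unit. Therefore $S/(y-1)^2S\cong(\mathbb Z/m)^2$.

So multiplication by $(y-1)^2$ on $S\cong\mathbb Z^{n-c}$ has invariant factors $1,\dots,1,m,m$. The nonzero invariant factors of $\mathsf M$ are then $c$, twice, and $n$, repeated $n-c-2$ times. We conclude that
$$\delta=\frac{N}{\gcd(N,c)}\left(\frac{N}{\gcd(N,n)}\right)^{(n-c-2)/2}=\operatorname{ord}(c\tau)\,s^{(n-c)/2-1}.$$
The statement about simple modules is the standard consequence for a prime affine algebra that is finite over its center. ∎

## References

- [ABRR] D. Arnaudon, E. Buffenoir, E. Ragoucy, P. Roche, *Universal solutions of quantum dynamical Yang–Baxter equations*, Lett. Math. Phys. 44 (1998).
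- [ATV1] M. Artin, J. Tate, M. Van den Bergh, *Some algebras associated to automorphisms of elliptic curves*, The Grothendieck Festschrift I (1990).
- [ATV2] M. Artin, J. Tate, M. Van den Bergh, *Modules over regular algebras of dimension 3*, Invent. Math. 106 (1991).
- [AZ] M. Artin, J. Zhang, *Noncommutative projective schemes*, Adv. Math. 109 (1994).
- [CKS1] A. Chirvasitu, R. Kanda, S. P. Smith, *Feigin and Odesskii's elliptic algebras*, arXiv:1812.09550.
- [CKS2] A. Chirvasitu, R. Kanda, S. P. Smith, *Elliptic R-matrices and Feigin and Odesskii's elliptic algebras*, arXiv:2006.12283.
- [DL] K. De Laet, *Character series and Sklyanin algebras at points of order 2*, arXiv:1412.7001.
- [DP] C. De Concini, C. Procesi, *Quantum groups*, Lecture Notes in Math. 1565 (1993).
- [Fr] C. Frønsdal, *Quasi-Hopf deformations of quantum groups*, Lett. Math. Phys. 40 (1997).
- [JKOS] M. Jimbo, H. Konno, S. Odake, J. Shiraishi, *Quasi-Hopf twistors for elliptic quantum groups*, arXiv:q-alg/9712029.
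- [KM] N. Katz, B. Mazur, *Arithmetic Moduli of Elliptic Curves*, Princeton (1985).
- [Le] T. Levasseur, *Some properties of non-commutative regular graded rings*, Glasgow Math. J. 34 (1992).
- [MPS] M. Matviichuk, B. Pym, T. Schedler, *Creating quantum projective spaces by deforming q-symmetric algebras*, arXiv:2411.10425.
- [MS] I. Mori, S. P. Smith, *m-Koszul Artin–Schelter regular algebras*, J. Algebra 446 (2016).
- [Od] A. Odesskii, *Elliptic algebras*, Russian Math. Surveys 57 (2002).
- [OF1] A. Odesskii, B. Feigin, *Sklyanin's elliptic algebras*, Funct. Anal. Appl. 23 (1989).
- [OF2] A. Odesskii, B. Feigin, *Elliptic Sklyanin algebras. The case of points of finite order*, Funct. Anal. Appl. 29 (1995).
- [PP] A. Polishchuk, L. Positselski, *Quadratic Algebras*, AMS (2005).
- [Sm1] S. P. Smith, *Simple modules over the 4-dimensional Sklyanin algebras at points of finite order*, arXiv:1802.06023.
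- [Sm2] S. P. Smith, *The four-dimensional Sklyanin algebras revisited*, arXiv:2610.25541.
- [SS] S. P. Smith, J. T. Stafford, *Regularity of the four dimensional Sklyanin algebra*, Compositio Math. 83 (1992).
- [St] J. T. Stafford, *Auslander-regular algebras and maximal orders*, J. London Math. Soc. 50 (1994).
- [TV] J. Tate, M. Van den Bergh, *Homological properties of Sklyanin algebras*, Invent. Math. 124 (1996).
- [Wa] C. Walton, *Representation theory of three-dimensional Sklyanin algebras*, arXiv:1107.2953.
- [WWY] C. Walton, X. Wang, M. Yakimov, *Poisson geometry and representations of PI 4-dimensional Sklyanin algebras*, arXiv:1802.06487.
- [YZ] A. Yekutieli, J. Zhang, *Rings with Auslander dualizing complexes*, J. Algebra 213 (1999).
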